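\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
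\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\hG}{\widehat G}
\newcommand{\st}{{}^*}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[The dynamical Mordell-Lang problem for algebraic groups]{The dynamical Mordell-Lang problem for endomorphisms of arbitrary algebraic groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an algebraic group over an algebraically closed field $K$ of characteristic $p$, let $\Phi$ be an endomorphism of $G$ followed by a translation, let $V\subset G$ be a subvariety, and let $\alpha\in G(K)$. We prove that $\{n\colon\Phi^n(\alpha)\in V\}$ is a union of finitely many arithmetic progressions and finitely many sets of sums $c_1p^{k_1}+\dots+c_rp^{k_r}$, where the exponents obey conditions which are linear in the $k_j$ and the $p^{k_j}$. The group need not be semiabelian, commutative or defined over a finite field, and there is no hypothesis on $\Phi$ or on $\dim(V)$. The proof combines a Mordell-Lang theorem for formal groups with a description of the polynomial values that are sums of boundedly many powers of $p$.
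\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, $K$ is an algebraically closed field of characteristic $p$, $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. A single integer counts as an arithmetic progression. Subvarieties are closed, and algebraic groups are smooth but otherwise arbitrary. An \emph{affine self-map} of an algebraic group $G$ is a map $\Phi(x)=g\varphi(x)$, where $g\in G(K)$ and $\varphi$ is an algebraic group endomorphism. Every regular self-map of a semiabelian variety is affine.

Given a self-map $\Phi$ of a variety, a point $\alpha$ and a subvariety $V$, the dynamical Mordell-Lang problem asks for the shape of the \emph{return set}
$$S=\{n\in\N_0\colon\Phi^n(\alpha)\in V\}.$$
In characteristic $0$ one expects a finite union of arithmetic progressions. In characteristic $p$, Ghioca and Scanlon conjectured \cite[Conjecture~13.2.0.1]{book} that one need only add finitely many \emph{$p$-sets} $\{\sum_jc_jp^{k_jn_j}\colon n_j\in\N_0\}$, with $c_j\in\Q$ and $k_j\in\N_0$. Corvaja, Ghioca, Scanlon and Zannier \cite{CGSZ} proved this for regular self-maps of $\G_m^N$ when $\dim(V)\le2$, extending the case of curves \cite{Ghioca}. They also proved it for endomorphisms of $\G_m^N$ none of whose iterates is a power of the Frobenius on a positive dimensional subgroup. They showed that any further progress, even for tori, has to deal with equations such as $P(n)=c_1p^{m_1}+\dots+c_sp^{m_s}$ with $s\ge3$.

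The conjecture turned out to be false as stated. Xie and Yang found counterexamples among translations of semiabelian varieties \cite{XY1} and among automorphisms of tori \cite{XY2}, and Gao and Yang \cite{GY} found the return set $\{p^a+p^{p^a}\colon a\in\N_0\}$. So the problem is to find a description which is true. Besides \cite{CGSZ}, the closest results are the following.
\begin{enumerate}
\item[(i)] The return sets are described for linear maps by Derksen \cite{Derksen}, and for self-maps of bounded degree, such as translations of algebraic groups, by Xie and Yang \cite{XY1}.
\item[(ii)] For a dominant self-map of a semiabelian variety, $S$ is a finite union of arithmetic progressions if at most one cohomological Lyapunov multiplier is a rational power of $p$ \cite[Theorem~1.4]{GY}.
\item[(iii)] For self-maps of semiabelian varieties defined over finite fields, $S$ has polylogarithmic growth outside finitely many arithmetic progressions \cite{GOSS}.
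\end{enumerate}

We give a description which holds for all affine self-maps of all algebraic groups. A subset of $\Z^r$ is \emph{semilinear} if it is a finite union of sets defined by finitely many linear inequalities and linear congruences with integer coefficients. For $k\in\N_0^r$ we write $p^k=(p^{k_1},\dots,p^{k_r})$.

\begin{definition}
An \emph{exponential $p$-set} is a subset of $\N_0$ of the form
$$\left\{c_1p^{k_1}+\dots+c_rp^{k_r}\colon k\in\N_0^r,\ (k,p^k)\in E\right\},$$
where $c_1,\dots,c_r\in\Q$ (zero is allowed) and $E\subset\Z^{2r}$ is semilinear.
\end{definition}

\begin{theorem}
\label{main}
Let $G$ be an algebraic group over $K$, let $\Phi$ be an affine self-map of $G$, let $V\subset G$ be a subvariety and let $\alpha\in G(K)$. Then $\{n\in\N_0\colon\Phi^n(\alpha)\in V\}$ is a union of finitely many arithmetic progressions and finitely many exponential $p$-sets.
\end{theorem}

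In particular, outside finitely many arithmetic progressions contained in it, $S$ has $O((\log X)^r)$ elements up to $X$, for some $r$ (see Lemma~\ref{power sums}). For semiabelian varieties the conditions involving $p^k$ are not needed, and we obtain the following more precise statement.

\begin{theorem}
\label{semiabelian}
If $G$ is a semiabelian variety over $K$, then the exponential $p$-sets in Theorem~\ref{main} may be taken of the form $\{f(p^{n_1},\dots,p^{n_l})\colon n_i\in\N_0\}$ with $f\in\Q[x_1,\dots,x_l]$.
\end{theorem}

For general groups those conditions cannot be dropped, because the set found by Gao and Yang occurs.

\begin{example}
Let $p\ge5$ and let $t\in K$ be transcendental over $\F_p$. On $\G_m^{p-1}\times\G_a^3$, let $\Phi$ multiply the first factor by $(t+j)_{1\le j<p}$ and act on the second by $(z,w_1,w_2)\mapsto(z^p,w_1^p+w_1,w_2^p+w_2)$. Let $\alpha=(1,\dots,1;t,t,t^2)$. By \cite[Section~4]{CGSZ}, a subvariety of the torus singles out the times $n=p^a+p^b$. For such $n$ put $x=t^{p^a}$, $y=t^{p^b}$, $X=t^{p^{p^a}}$ and $Y=t^{p^{p^b}}$. The torus coordinates of $\Phi^n(\alpha)$ are $(x+j)(y+j)$, while $w_1-z-t=X+Y$ and $w_2-z^2-t^2=X^2+Y^2$. So the resultant of $(T-x)(T-y)$ and $(T-X)(T-Y)$ is a fixed polynomial in the coordinates of $\Phi^n(\alpha)$. It vanishes exactly when $b=p^a$ or $a=p^b$. The resulting return set $\{p^a+p^{p^a}\}$ is too thin to contain an infinite set of the form in Theorem~\ref{semiabelian}.
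\end{example}

We do not claim that every exponential $p$-set is a return set, and our proofs are not effective. Their Diophantine ingredient is the next theorem. The case $s\le2$ is treated in \cite[Section~5]{CGSZ}; see \cite{CZ13,DNR} for perfect powers with four terms.

\begin{theorem}
\label{diophantine}
Let $P\in\Q[x]$ be nonconstant and let $c_1,\dots,c_s\in\Q$. The integers $n$ such that $P(n)=c_1p^{m_1}+\dots+c_sp^{m_s}$ for some $m_i\in\Z$ lie in finitely many sets $\{d_1p^{k_1}+\dots+d_rp^{k_r}\colon k_j\in\N_0\}$ with $d_j\in\Q$.
\end{theorem}

The method of \cite{CGSZ} places the orbit in a finitely generated group and applies the theorem of Moosa and Scanlon \cite{MS}. Once $G$ has a unipotent part there is usually no such group, so we argue locally. A decomposition by slopes first reduces the problem to commutative $G$. Over a suitable local field, the formal group of $G$ then splits into two factors. On one of them the orbit is an analytic image of a progression in a torus. The other carries a totally inseparable endomorphism, which allows us to replace it by its special fibre and to describe the relevant intersections by orbits of the Frobenius. This leaves exponential equations in characteristic $0$, which are solved by Theorem~\ref{diophantine}, and in rings of Witt vectors.

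Section~\ref{section formal} contains the Mordell-Lang statements for formal groups. Section~\ref{section commutative} reduces to commutative groups, and Section~\ref{section reduction} reduces to exponential equations. These are solved in Section~\ref{section diophantine}. We prove Theorems~\ref{main} and~\ref{semiabelian} in Section~\ref{section proofs}.

\section{The Mordell-Lang problem for formal groups}
\label{section formal}

Let $q$ be a power of $p$, let $\cO=\Fq[[t]]$ and $L=\Fq((t))$, and let $C$ be the completion of the perfect closure of $L$. Let $\fm$ and $\fm_C$ be the maximal ideals of the valuation rings of $L$ and $C$. A \emph{formal group} $H$ is a commutative formal group law in variables $z=(z_1,\dots,z_d)$. The groups $H(\fm)\subset H(\fm_C)$ are the sets $\fm^d\subset\fm_C^d$ with this law. The use of local fields and compactness in the Mordell-Lang problem goes back to \cite{AV,Rossler}, and Ziegler \cite{Ziegler} proved a formal Mordell-Lang theorem for $\Z_p$-modules of finite rank. We need modules of infinite rank, and an exact description of the intersection.

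\subsection{Formal groups over a finite field}

Let $H$ be a formal group over $\Fq$, and let $F(z)=z^q$ be its Frobenius. It is central in the pro-$p$ ring $\cE=\End_{\Fq}(H)$. Two endomorphisms which agree modulo $(z_1^q,\dots,z_d^q)$ agree on $\ker F$, so they differ by an element of $F\cE$. Hence $\cE/F\cE$ is finite, and $\cE$ is a finitely generated module over $\Lambda=\Z_p[[F]]$.

Let $\Gamma=\cE c_1+\dots+\cE c_l$, where $c_i\in H(\fm_C)$. This is a compact group, and the open subgroups $F^k\Gamma$ form a basis of neighbourhoods of $0$. Following \cite{MS}, an \emph{$F$-set} is a set
$$\{F^{m_1}a_1+\dots+F^{m_s}a_s\colon m_i\in\N_0\}+\Gamma',$$
where $s\ge0$, $a_i\in\Gamma$, and $\Gamma'\subset\Gamma$ is a $\Lambda$-submodule.

\begin{proposition}
\label{constant}
Let $Z$ be the set of common zeros in $\Gamma$ of a family of series in $\Fq[[z]]$. Then $Z$ is a finite union of $F$-sets.
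\end{proposition}

\begin{proof}
Such zero sets satisfy the descending chain condition, so we use Noetherian induction. Note that $x\in Z$ if and only if $Fx\in Z$. We may assume $Z\ne\emptyset$, and then $0\in Z$.

Let $B\subset C$ be the ring of values of power series over $\Fq$ at the coordinates of the $c_i$. It is a complete Noetherian local domain with residue field $\Fq$, and the points of $\Gamma$ have coordinates in its maximal ideal $\mathfrak b$. Fix a topological $\Fq$-basis $e_0=1,e_1,e_2,\dots$ of $B$ with $e_j\in\mathfrak b$ for $j\ge1$. Fix also finitely many equations $f$ for $Z$. For $a\in\Gamma$ expand each of them as
$$f(a+z)=\sum_jf_j(z)e_j,\qquad f_j\in\Fq[[z]],$$
and let $Z_a$ be the set of common zeros in $\Gamma$ of all the $f_j$. We claim:
\begin{enumerate}
\item[(a)] $Z_a\subset Z$, and $F^ma+Z_a\subset Z$ for all $m\ge0$;
\item[(b)] for some $k$, if $b\in\Gamma$ and $a+F^kb\in Z$, then $b\in Z_a$.
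\end{enumerate}
Part (a) holds because $f_0=f$ and $f(F^ma+z)=\sum f_j(z)e_j^{q^m}$.

For (b), choose $s$ such that $f_i=\sum_{j\le s}g_{ij}f_j$ for all $i>s$, with $g_{ij}\in\Fq[[z]]$. Then $f(a+z)=\sum_{j\le s}f_j(z)h_j(z)$, where $h_j=e_j+\sum_{i>s}g_{ij}e_i\in B[[z]]$. The $h_j(0)$ are linearly independent over $\Fq$. Let $E=\Frac B$. A nonzero element of $\bigcap_lE^{q^l}$ has trivial divisor on the normalization of $B$, which is complete local with finite residue field; so it is a unit there, and hence a root of unity. As $E\subset C$, this gives $\bigcap_lE^{q^l}=\Fq$. Therefore the $h_j(0)$ are independent over $E^{q^l}$ for some $l$. Since $B$ is finite over $B^{q^l}$, there are $E^{q^l}$-linear maps $\ell_0,\dots,\ell_s\colon E\to E$ which preserve $B$ and satisfy $\det(\ell_ih_j(0))\ne0$. For $k\ge l$ and $b\in\Gamma$ we have $\ell_ih_j(F^kb)\equiv\ell_ih_j(0)$ modulo $\mathfrak b^{q^k}$. So for large $k$ we get $\det(\ell_ih_j(F^kb))\ne0$ for all $b$. Applying the $\ell_i$ to the relation $\sum_{j\le s}f_j(b)^{q^k}h_j(F^kb)=0$ now proves (b).

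Let $\Gamma'=\{a\in\Gamma\colon a+Z\subset Z\}$. It is a closed submonoid of a compact group, hence a subgroup. By (a) and (b), $a\in\Gamma'$ if and only if $Z_a=Z$, and in that case $Fa\in\Gamma'$. So $\Gamma'$ is a $\Lambda$-submodule. By (b), the compact set $Z\setminus(\Gamma'+F\Gamma)$ is covered by the sets $a+Z_a$, for $a$ in a finite subset $A$ of $\Gamma\setminus\Gamma'$. If $x\in Z\setminus\Gamma'$, write $x=h+F^mx'$ with $h\in\Gamma'$, $x'\in\Gamma$ and $m$ maximal. Then $x'\in Z\setminus(\Gamma'+F\Gamma)$. Using (a) and $FZ_a\subset Z_a$, we obtain
$$Z=\Gamma'\cup\bigcup_{a\in A}\left(\{F^ma\colon m\in\N_0\}+Z_a+\Gamma'\right).$$
The induction hypothesis applies to each $Z_a\subsetneq Z$.
\end{proof}

\subsection{Formal groups over $\Fq[[t]]$}

Now let $H$ be a formal group over $\cO$. A bar denotes reduction modulo $t$. Let $\Psi$ be an endomorphism of $H$ such that, for some power $Q$ of $p$,
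\begin{equation}
\label{inseparable}
\cO[[z^Q]]\subset\Psi^*\cO[[z]]\subset\cO[[z^p]].
\end{equation}
Let $M\subset H(\fm)$ be a compact subgroup such that $\Psi M$ is an open subgroup of $M$. The $\Psi^kM$ then form a basis of neighbourhoods of $0$ in $M$.

Let $L\{z\}$ be the ring of power series which converge near $0$. It is a Noetherian local ring with completion $L[[z]]$, and it contains the localization $\cO[[z]]_{(z)}$. We call $Z\subset M$ \emph{admissible} if for each $a\in M$ the set $Z-a$ is defined in $M$, near $0$, by finitely many elements of $L\{z\}$ which are integral over $\cO[[z]]_{(z)}$.

\begin{theorem}
\label{formal}
There is a group isomorphism $\theta\colon H(\fm_C)\to\overline H(\fm_C)$ with the following properties.
\begin{enumerate}
\item We have $\theta\varphi=\overline\varphi\theta$ for each endomorphism $\varphi$ of $H$ commuting with $\Psi$.
\item Each admissible set is a finite union of sets $a+\{x\in\Psi^kM\colon\theta(x)\in Y\}$, where $a\in M$ and $Y$ is the zero set of a family of series in $\Fq[[z]]$.
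\end{enumerate}
\end{theorem}

\begin{proof}
The map $\theta$ is built as in the rigidity of the universal cover of a $p$-divisible group \cite{SW}. By \eqref{inseparable}, $\Psi$ and $\overline\Psi$ are finite and radicial, so they are bijective on $\fm_C^d$. They agree modulo $t$, and they turn congruences modulo $t^j$ into congruences modulo $t^{pj}$. Hence the limits
$$\theta(x)=\lim_k\overline\Psi{}^k\Psi^{-k}x,\qquad\theta^{-1}(y)=\lim_k\Psi^k\overline\Psi{}^{-k}y$$
exist, and $y=\theta(x)$ if and only if $\overline\Psi{}^{-k}y\equiv\Psi^{-k}x\pmod t$ for all $k$. This characterization shows that $\theta$ is a group isomorphism satisfying (1).

Let $D_j$ be the Hasse derivatives of $L$, defined by $h(t+\epsilon)=\sum D_jh\,\epsilon^j$. They act on $\cO[[z]]$ through the coefficients, and
\begin{equation}
\label{Hasse}
D_j(g(b))=(D_jg)(b)\qquad\text{if }g\in\cO[[z^{p^k}]],\ b\in\fm^d,\ j<p^k.
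\end{equation}
Let $\cU$ be an ultrafilter on $M$ which converges to $0$. For $\cU$-almost all $x$ we have $\Psi^{-k}x\in M$. So $x\mapsto\Psi^{-k}x$ defines a point $\xi_k$ over the ultrapower $L^M/\cU$, a field on which the $D_j$ act. Let $\fp_k$ and $R_k$ be the kernel and the image of the map $f\mapsto f(\xi_k)$ on $\cO[[z]]$, and put $\fp=\fp_0$. By \eqref{inseparable}, $R_k\subset R_{k+1}$ is finite and radicial, and $\fp_k$ is the radical of the ideal generated by $(\Psi^k)^*\fp$.

\emph{Step 1: a point $x\in\fm_C^d$ is a zero of $\fp$ if and only if $\theta(x)$ is a zero of $\overline\fp$.}
Let $f\in\fp$ and $g=f\circ\Psi^k\in\cO[[z^{p^k}]]$. By \eqref{Hasse}, $D_jg\in\fp_k$ for $j<p^k$. Taylor's formula gives
$$\overline g=\sum_j(-t)^jD_jg,\qquad g=\sum_jt^j\,\overline{D_jg}.$$
If $x$ is a zero of $\fp$, then $\Psi^{-k}x$ is a zero of $\fp_k$, so $\overline f(\overline\Psi{}^k\Psi^{-k}x)\equiv0\pmod{t^{p^k}}$. In the limit, $\overline f(\theta(x))=0$. If $y$ is a zero of $\overline\fp$, then $\overline\Psi{}^{-k}y$ is a zero of $\overline{\fp_k}$, so $f(\Psi^k\overline\Psi{}^{-k}y)\equiv0\pmod{t^{p^k}}$. In the limit, $f(\theta^{-1}(y))=0$.

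\emph{Step 2: the ideal $\fp L\{z\}$ is prime.}
Let $R=\bigcup R_k$, and let $\fn$ be the kernel of the map $R\to\cO$, $f(\xi_k)\mapsto f(0)$, which is well defined by continuity. Writing $f(\xi_k)=(f\circ\Psi^l)(\xi_{k+l})$ with $l$ large, we see from \eqref{Hasse} that the $D_j$ preserve $R$ and $\fn$. The normalization $\widetilde R$ of $R$ is the union of the Noetherian normal domains $\widetilde R_k=\widetilde R\cap\Frac R_k$, so it is completely integrally closed. Then so is $\widetilde R[[\epsilon]]$ \cite[V, \S1, no.~4]{Bourbaki}. Hence the ring homomorphism $T=\sum\epsilon^jD_j$ maps $\widetilde R$ into $\widetilde R[[\epsilon]]$; this is an argument of Seidenberg \cite{Seidenberg}.

Let $\fq$ be a prime of $\widetilde R$ above $\fn$. The prime $T^{-1}(\fq[[\epsilon]])$ contains $\fn$ and is contained in $\fq$, so it equals $\fq$. Thus the $D_j$ preserve $\fq$. Suppose $\fq'$ is another prime above $\fn$. Since $\widetilde R/\fq$ is integral over $\cO$, the ideal $\fq+\fq'$ contains some $t^j$, and therefore contains $D_jt^j=1$. This is impossible: $\widetilde R$ is local, being a domain integral over the complete local ring $R_0$. So $\cO[[z]]_{(z)}/\fp$ is unibranch. It is excellent, hence its completion $L[[z]]/\fp L[[z]]$ is a domain. Step 2 follows by faithful flatness.

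\emph{Step 3.}
Let $Z$ be admissible. By compactness and translation, it suffices to describe $Z$ near $0$, and we may assume $0\in Z$. Let $I\subset\cO[[z]]$ be the radical ideal of the series which vanish on a neighbourhood of $0$ in $Z$, and let $\fp'$ be a minimal prime of $I$. The sets $\{x\in Z\cap\Psi^kM\colon g(x)\ne0\}$ with $g\notin\fp'$ form a filter base. Take for $\cU$ an ultrafilter containing them. Then $I\subset\fp\subset\fp'$, so $\fp=\fp'$.

Let $f\in L\{z\}$ be one of the local equations of $Z$. It satisfies $a_0f^n+\dots+a_n=0$ with $a_i\in\cO[[z]]$ and $a_0(0)\ne0$; in particular $a_0\notin\fp$. If $i$ is maximal with $a_i\notin\fp$, then $f^{n-i}(a_0f^i+\dots+a_i)\in\fp L\{z\}$. The second factor is nonzero at $\cU$-almost all points. So $f\in\fp L\{z\}$ by Step 2, and near $0$ every zero of $\fp$ in $M$ lies in $Z$. Conversely, near $0$ each point of $Z$ is a zero of one of the minimal primes of $I$. Step 1 completes the proof.
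\end{proof}

\subsection{Semilinear sets}

Semilinear sets are closed under Boolean operations and projections. Each semilinear subset of $\N_0^r$ is a finite union of sets $v_0+\N_0v_1+\dots+\N_0v_l$ with $v_i\in\N_0^r$. For both facts see \cite{GS}.

\begin{lemma}
\label{power sums}
Let $\sigma(k)=c_1\lambda^{k_1}+\dots+c_r\lambda^{k_r}$ for $k\in\Z^r$, where $\lambda,c_j\in\C$ and $|\lambda|>1$. The set $\{\sigma=0\}$ is semilinear, and so is $\{\sigma\ge0\}$ if $\lambda=p$ and the $c_j$ are real. If no nonempty subsum vanishes, then $|\sigma(k)|\gg|\lambda|^{\max k_j}$.
\end{lemma}

\begin{proof}
We may assume all $c_j\ne0$. If the $k_j$ differ pairwise by more than a suitable constant, the largest term dominates. Otherwise some $k_i-k_j$ takes one of finitely many values; we merge these two terms and use induction on $r$.
\end{proof}

\section{Reduction to commutative groups}
\label{section commutative}

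\begin{remark}
\label{moves}
The classes of sets in Theorems~\ref{main} and~\ref{semiabelian} are stable under finite unions and under $n\mapsto Nn+r$. So we may replace $\Phi$ by an iterate and $\alpha$ by finitely many points of its orbit. We may also enlarge $K$, and conjugate $\Phi$ by a translation, which does not change $\varphi$. Suppose $G'$ is a $\varphi$-stable closed subgroup and there are only finitely many cosets $\Phi^n(\alpha)G'$. The sequence of these cosets is then eventually periodic, and the above operations replace $G$ by $G'$. This applies to the identity component of $G$. It also applies to $\varphi^k(G)$, because $\Phi^n(\alpha)^{-1}\Phi^{n+1}(\alpha)\in\varphi^n(G)$. So we may assume that $G$ is connected and that $\varphi$ is an isogeny.
\end{remark}

The next proposition reduces Theorem~\ref{main} to commutative groups: one lifts $\alpha$ to $X$ and pulls back $V$.

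\begin{proposition}
\label{embedding}
Let $K$ be uncountable, let $G$ be connected and let $\varphi$ be an isogeny. After replacing $\Phi$ by an iterate, there are a variety $X$ with a self-map, an equivariant surjection $X\to G$, and an equivariant closed immersion of $X$ into a commutative algebraic group with an affine self-map.
\end{proposition}

Let $\Omega=K((t^{\Q}))$ be the field of Hahn series, with its valuation $v$; it is complete and algebraically closed. Let $G$ be connected and linear. For $x\in G(\Omega)$ let $v(x)$ be the infimum of $v(f(x))$ over the $f\in K[G]$ with $f(1)=0$. In this section $\hG=\{x\colon v(x)>0\}$. This is a complete group on which $v(xy)\ge\min(v(x),v(y))$, and $v$ is invariant under inversion and conjugation. Homomorphisms do not decrease $v$, and isogenies are bijective on these groups. If $N$ is a smooth normal subgroup, each point of $\widehat{G/N}$ has a lift with the same value of $v$. For $s\ge0$ we define the normal subgroup
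$$\hG_s=\Bigl\{x\in\hG\colon\inf_{n\in\Z}p^{-sn}v(\varphi^nx)>0\Bigr\}.$$

\begin{lemma}
\label{slopes}
After replacing $\varphi$ by an iterate, only finitely many $\hG_s$ are nontrivial, and $\hG$ is their direct product. There is $c>0$ such that the components $x_s$ of each $x\in\hG$ satisfy
\begin{equation}
\label{slope bound}
v(\varphi^nx_s)\ge c\,p^{sn}v(x)\qquad\text{for all }n\in\Z.
\end{equation}
\end{lemma}

\begin{proof}
Any finite decomposition into $\varphi$-invariant direct factors which satisfies \eqref{slope bound} is the stated one. Indeed, if $x\in\hG_{s'}$, then $v(x_s)\ge cp^{-sn}v(\varphi^nx)\gg p^{(s'-s)n}$ for all $n\in\Z$, so $x_s=1$ for $s\ne s'$.

If $G$ is almost simple, the isogeny theorem \cite[\S11]{Steinberg} shows that an iterate of $\varphi$ is an inner automorphism composed with the $p^s$-Frobenius, for some $s\ge0$. This iterate multiplies $v$ by $p^s$.

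If $G$ is a torus or a vector group, then $\varphi$ is an invertible matrix, with integral entries, over a complete discretely valued division ring. This ring is $\Q_p$ in the first case. In the second it is the skew field $K((\tau))$, where $\tau(x)=x^p$. Matrices over it act on $\hG$, and a matrix of valuation at least $k$ multiplies $v$ by at least $p^k$. The decomposition by the slopes of the Newton polygon (see \cite[Section~2]{Maurischat} for division rings) gives orthogonal idempotents $e_s$ with sum $1$, commuting with $\varphi$, such that $\varphi^ne_s$ has valuation at least $sn-O(1)$ for all $n\in\Z$. The factors $e_s\hG$ satisfy \eqref{slope bound}.

In all other cases $G$ has a proper nontrivial connected normal subgroup $N$ which is stable under an iterate of $\varphi$. One can take the radical, the unipotent radical, the derived group, the subgroup of $p$-th powers, or a simple factor. By induction we may assume the lemma for $N$ and $G/N$.

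Let $\bar x\in(\widehat{G/N})_s$, and lift each $\varphi^n\bar x$ to $y_n$ with $v(y_n)\gg p^{sn}v(\bar x)$. The elements $e_n=y_{n+1}^{-1}\varphi(y_n)\in\widehat N$ obey the same bound. We solve $z_{n+1}=e_n\varphi(z_n)$ for $n\in\Z$, separately in each factor $\widehat N_{s'}$. For $s'=s$ we start from $z_0=1$. For $s'>s$ and for $s'<s$ we take, respectively,
$$z_n=e_{n-1}\,\varphi(e_{n-2})\,\varphi^2(e_{n-3})\cdots,\qquad z_n=\varphi^{-1}(e_n^{-1})\,\varphi^{-2}(e_{n+1}^{-1})\cdots.$$
By \eqref{slope bound} for $N$ the products converge, and in all three cases $v(z_n)\gg p^{sn}v(\bar x)$. Now $\varphi^n(y_0z_0)=y_nz_n$. So $\bar x$ has a lift $x'\in\hG_s$ with $v(\varphi^nx')\gg p^{sn}v(\bar x)$, uniformly in $\bar x$.

Hence the $\hG_s$ generate $\hG$. A product of elements of distinct $\hG_s$ is trivial only if all its factors are, as one sees first in $G/N$ and then in $N$. As the $\hG_s$ are normal, the product is direct. Finally, each $x$ is a product of lifts as above and of an element $x''\in\widehat N$ with $v(x'')\gg v(x)$. This gives \eqref{slope bound}.
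\end{proof}

Let $G_s$ be the Zariski closure of $\hG_s$ in $G_\Omega$. It is stable under the automorphism $t^a\mapsto t^{2a}$ of $\Omega$, whose fixed field is $K$, so it is defined over $K$. It is connected and $\varphi$-stable. The $G_s$ commute with each other, and they generate $G$ because $\hG$ is Zariski dense. Let $Z_s$ be the reduced identity component of the centre of $G_s$.

\begin{lemma}
\label{finite span}
Let $H=G_s/Z_s$, and let $\Phi$ be an affine self-map of $H$ with endomorphism $\varphi$. For each $f\in K[H]$ there are a finite dimensional space $W\subset K[H]$ and integers $r_n\ge0$ such that, for all $n\ge0$, $f\circ\Phi^n$ is the $p^{r_n}$-th power of an element of $W$.
\end{lemma}

\begin{proof}
The translates of $f$ span a finite dimensional space, and the $r_n$ below do not depend on $f$. So we may assume $\Phi=\varphi$.

Each $y\in\hG\cap G_s(\Omega)$ equals $y_sy'$, where $y'$ commutes with $\hG_s$ and hence lies in $Z_s$. So \eqref{slope bound} gives $v(\varphi^nx)\gg p^{sn}v(x)$ on $\widehat H$. Thus $\varphi^n\colon H\to H$ vanishes to order $\gg p^{sn}$ at the identity. Its kernel therefore contains the kernel of the $p^{r_n}$-Frobenius, for some $r_n\ge0$ with $p^{r_n}\gg p^{sn}$. Hence $f\circ\varphi^n=f_n^{p^{r_n}}$ with $f_n\in K[H]$.

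Fix $x\in G_s(\Omega)$ and put $x_n=\varphi^nx$. Choose $\rho>0$ such that $xyx^{-1}\in\hG$ whenever $v(y)\ge\rho$. If $y\in G_s(\Omega)$ and $v(y)\ge\rho p^{sn}/c$, then $v(\varphi^{-n}y_s)\ge\rho$, and so
$$x_nyx_n^{-1}=\varphi^n\bigl(x\,\varphi^{-n}(y_s)\,x^{-1}\bigr)\,y'\in\hG.$$
By Cauchy's inequalities, for each $k$ the matrix of the conjugation by $x_n^{\pm1}$ on the $k$-jets of functions at $1\in G_s$ has entries of valuation at least $-O(p^{sn})$. For large $k$ this representation of $H$ has finite kernel, so $K[H]$ is integral over the ring generated by those entries. Hence $v(f(x_n))\ge-O(p^{sn})$, which means that $v(f_n(x))$ is bounded below.

Take a normal projective compactification of $H$. Since $K$ is uncountable, for each boundary divisor there is a transversal arc $x\in H(K((t)))$ such that $v(f_n(x))$ is the order of $f_n$ along the divisor, for all $n$. This arc lifts to $G_s(\Omega)$. So the $f_n$ have poles of bounded order, and they span a finite dimensional space.
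\end{proof}

\begin{proof}[Proof of Proposition~\ref{embedding}]
The conclusion passes to products and to equivariant surjective images. By Rosenlicht's decomposition \cite[Theorem~5.1.1]{Brion}, $G$ is a quotient of the product of its largest connected linear subgroup and its largest anti-affine subgroup. Both are $\varphi$-stable, and the second is central. So we may assume that $G$ is linear.

Let $T_0$ be a maximal torus of the radical, and let $G'$ be generated by the derived group and the unipotent radical. Then $G=G'T_0$. Up to an inner automorphism $\varphi$ preserves $T_0$, so $\Phi$ lifts to an affine self-map of $G'\rtimes T_0$. Replacing $G$ by this group, we obtain an equivariant homomorphism $G\to T_0$ which is a closed immersion on each torus of the radical.

Since $G$ is a quotient of $\prod G_s$, it suffices to treat one $G_s$. Write $Z_s=T\times U$, with $T$ a torus and $U$ unipotent. The torus $T$ is central in $G$, so $G_s\to(G_s/T)\times T_0$ is a closed immersion. It remains to embed $G_s/T$. This is a $U$-torsor over the affine variety $H=G_s/Z_s$, so it is trivial. In a trivialization,
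$$\Phi(h,u)=(\Phi(h),\varphi(u)+c(h))$$
for some morphism $c\colon H\to U$. Embed $U$ in a power of a group $W_e$ of Witt vectors, so that $c$ becomes a tuple of elements of $W_e(K[H])$. Let $\mathbf c$ be this tuple, extended by the Teichm\"uller lifts $[f]$ of finitely many generators of $K[H]$.

Let $\mathsf D$ be the ring of endomorphisms of $W_e$ generated by $W_e(K)$, the Frobenius $\mathsf F$ and the shift $\mathsf V$. It is left Noetherian. By Lemma~\ref{finite span}, each entry of each $\mathbf c\circ\Phi^n$ is a sum of terms $\mathsf V^i\mathsf F^r[w]$, with $w$ in a fixed finite dimensional space. All these $[w]$ lie in the $\mathsf D$-module generated by the $\mathsf V^j[\mu]$, where $j<e$ and $\mu$ is a monomial of degree $p^j$ in a basis of that space. So, for some $n$, the entries of $\mathbf c\circ\Phi^n$ are $\mathsf D$-combinations of those of $\iota=(\mathbf c\circ\Phi^i)_{0\le i<n}$. Thus $\iota$ is a closed immersion of $H$ into a power of $W_e$, and $\iota\circ\Phi=\psi\circ\iota$ for an endomorphism $\psi$.

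Let $A$ be the closed subgroup generated by $\iota(H)$. It is $\psi$-stable, and a coordinate projection gives a homomorphism $\ell\colon A\to U$ with $c=\ell\circ\iota$. Hence $H\times U$ embeds equivariantly in $A\times U$, with the endomorphism $(a,u)\mapsto(\psi a,\varphi u+\ell a)$.
\end{proof}

\section{Reduction of the dynamical problem to exponential equations}
\label{section reduction}

A \emph{Weil number} is an algebraic integer all of whose conjugates have absolute value $p^{a/2}$, for one $a\in\N$. We consider two types of equations in the unknowns $(n,m)\in\N_0\times\N_0^s$.
\begin{enumerate}
\item[(A)] $u_n=\sum_ic_i\lambda^{m_i}$. Here $(u_n)$ is a linear recurrence sequence over $\overline\Q$, the $c_i$ are algebraic numbers, and $\lambda$ is a Weil number.
\item[(B)] $u_n=\sum_ic_i[\kappa^{m_i}]$ in a ring $W_j(K')$ of Witt vectors of finite length. Here $K'$ is algebraically closed of characteristic $p$, $\kappa\in K'^*$, $c_i\in W_j(K')$, and $(u_n)$ satisfies a monic linear recurrence over $W_j(K')$.
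\end{enumerate}

\begin{theorem}
\label{reduction}
If $G$ is commutative, then the return set $S$ is a finite union of sets $NS'+r$, with $N\in\N$ and $r\in\N_0$, of the following kind. The set $S'$ consists of the $n$ for which there is $m$ such that $(n,m)$ lies in a given semilinear set and solves finitely many given equations of types \textup{(A)} and \textup{(B)}. If $G$ is semiabelian, type \textup{(B)} does not occur.
\end{theorem}

\begin{proof}
We use induction on $\dim(G)$. By Remark~\ref{moves} we may assume that $G$ is connected and $\alpha=0$, so that $\Phi^n(\alpha)=(1+\varphi+\dots+\varphi^{n-1})g$.

\emph{Step 1: an auxiliary isogeny.}
For large $e$, multiplication by $p$ is an isogeny of $p^eG$. So this group contains no $\G_a$ and is semiabelian. Hence $p^e\chi(\varphi)=0$ for some monic $\chi\in\Z[x]$. If $P\in\Z[x]$ is monic and coprime to $\chi$, then $\Z[\varphi]/(P(\varphi))$ is finite, and the orbit has finite image in $G/P(\varphi)G$. By Remark~\ref{moves} and induction, we may therefore assume that
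\begin{equation}
\label{isogenies}
P(\varphi)\text{ is an isogeny for every monic }P\text{ coprime to }\chi.
\end{equation}
Choose such a $P$ whose reduction modulo $p$ vanishes to order at least $\dim(G)$ at each eigenvalue of $d\varphi$ that is algebraic over $\F_p$. Put $\Psi=P(\varphi)$.

\emph{Step 2: passage to a local field.}
Choose a finitely generated $\F_p$-algebra $A\subset K$ over which $G$ extends to a smooth group scheme (with semiabelian fibres if $G$ is semiabelian), and over which $\varphi$, $g$ and $V$ are defined. We may assume that, over $A$, $\Psi$ is the composition of an isogeny through which a power of the relative Frobenius factors, followed by an \'etale isogeny. We may also assume that $\mu$, $P(\mu)$ and $\chi(\mu)$ are units of $A$ for each transcendental eigenvalue $\mu$ of $d\varphi$. After a localization, $A$ is \'etale over a polynomial ring. Lift the coordinates of a closed point to algebraically independent power series; Hensel's lemma then embeds $A$ in some $\cO=\Fq[[t]]$. We work over $\cO$ from now on, and $\hG$ denotes the formal group of $G$.

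In the profinite ring $\End(\hG)$, the sequence $\Psi^{n!}$ converges to an idempotent. This gives a $\varphi$-stable decomposition $\hG=H_0\times H_1$ into formal groups, where $\Psi$ is topologically nilpotent on $H_0$ and invertible on $H_1$. The eigenvalues of $d\varphi$ on $H_0$ are the algebraic ones, and those on $H_1$ are the transcendental ones. So $d\Psi=0$ on $H_0$, and $\Psi|_{H_0}$ satisfies \eqref{inseparable}. On $H_1$ both $\varphi$ and $\chi(\varphi)$ are invertible, and hence $p^e=0$.

Modulo $t$ the orbit is eventually periodic. Choose a multiple $N$ of the period such that $\phi=\varphi^N$ satisfies $d\phi\equiv1\pmod t$ on $H_1$. By Remark~\ref{moves}, it suffices to treat sequences
$$x_n=(1+\phi+\dots+\phi^{n-1})b,\qquad b=(b_0,b_1)\in\hG(\fm).$$
Write $x_n=(x_n',x_n'')$. Using \eqref{isogenies}, choose $j\in\Z$ such that $\Delta=\phi-1+jp^e$ is an isogeny of $G$. On $H_1$ we have $\Delta=\phi-1$, $d\Delta\equiv0\pmod t$ and $\det d\Delta\ne0$.

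\emph{Step 3: linearization on $H_1$.}
We use a form of the Poincar\'e-Dulac argument. Let $\fn$ be the ideal of the origin in the Tate algebra of the polydisc $|z|\le|t|$ of $H_1$. The operator $\Delta^*$ has norm at most $|t|^k$ on $\fn^k$. So, if $\chi_1$ is the characteristic polynomial of $d\Delta$ on $H_1$, then $\chi_1(\Delta^*)$ is invertible on $\fn^k$ for some $k\ge2$. The generalized kernel $W$ of $\chi_1(\Delta^*)$ in $\fn$ therefore maps isomorphically onto its generalized kernel in $\fn/\fn^k$. Thus $W$ is finite dimensional and contains a system $w$ of local coordinates. It is stable under $\phi^*$. The eigenvalues $\mu_1,\dots,\mu_r$ of $\phi^*$ on $W$ are monomials in those of $d\phi$, so they lie in $1+\fm$. Write $w=\sum w^{(i)}$ as a sum of generalized eigenvectors. For $n$ divisible by a large power of $p$ we have $w\circ\phi^n=\sum\mu_i^nw^{(i)}$.

Let $c=\Delta^lb_1$, which tends to $0$ as $l\to\infty$. For large $l$ the series
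$$E_0(u)=w^{-1}\Bigl(\sum_i(1+u_i)w^{(i)}(c)\Bigr)$$
has coefficients in $\fm$, and $E_0(0)=c$. Put $E(u)=\Delta^{-l-1}(E_0(u)-c)$, using the local inverse of $\Delta$ at $0$. This series converges near $u=0$. We have $\Delta^{l+1}x_n''=\phi^nc-c$. Also $x_n''$ is periodic modulo each power of $t$, because $\phi$ is invertible on $H_1$. So, for all $n$ divisible by a suitable $N'$,
\begin{equation}
\label{parametrization}
x_n''=E(\mu_1^n-1,\dots,\mu_r^n-1).
\end{equation}
The integer $N'$ does not depend on $V$. Replacing $V$ by its preimages under $\Phi$, we need only consider the subsequence $x_{N'n}$.

\emph{Step 4: the formal Mordell-Lang theorem.}
Let $H=H_0\times\widehat{\G}_m^r$. Extend $\Psi$ to $H$ as multiplication by $p$ on the second factor, and let $\phi'=\phi^{N'}\times1$. The points
$$\xi_n=(x'_{N'n};\mu_1^{N'n}-1,\dots,\mu_r^{N'n}-1)\in H(\fm)$$
satisfy $\xi_{n+1}=\phi'\xi_n+\xi_1$. Let $M$ be the product of the closure of $\Z[\varphi]b_0$ and the closed subgroup generated by the second component of $\xi_1$. Since $\Z[\varphi]/(\Psi)$ is finite, $\Psi M$ is open in $M$. Taking $N'$ sufficiently divisible, we may assume that $E$ converges, with small values, on a polydisc containing the second factor of $M$. By \eqref{parametrization}, $x_{N'n}\in V$ if and only if $\xi_n$ lies in
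$$Z=\{(z,u)\in M\colon z+E(u)\in V\}.$$

The set $Z$ is admissible. Indeed, in coordinates $y$ centred at a point of $M$, the map $z+E(u)$ is a point of $G$ over $L\{y\}$. Its image $\Delta^{l+1}z+E_0(u)-c$ under the finite morphism $\Delta^{l+1}$ of $G_L$ is defined over $\cO[[y]]_{(y)}$. So the point itself is defined over a finite $\cO[[y]]_{(y)}$-subalgebra of $L\{y\}$, and the pullback of $V$ is given by finitely many elements of that subalgebra.

We apply Theorem~\ref{formal}. A condition $\xi_n\in a+\Psi^kM$ is eventually periodic in $n$. Let $\Gamma=\cE\theta(\xi_1)+\cE\theta(a)$, where $\cE=\End(\overline H)$. The sequence $\eta_n=\theta(\xi_n-a)$ lies in $\Gamma$, and $\eta_{n+1}-\overline{\phi'}\eta_n$ is constant. By Proposition~\ref{constant}, we are left with finitely many conditions, each asking for $m\in\N_0^s$ such that
\begin{equation}
\label{module equation}
\eta_n=F^{m_1}a_1+\dots+F^{m_s}a_s\quad\text{in }B=\Gamma/\Gamma'.
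\end{equation}

\emph{Step 5: splitting the equation.}
The $\Lambda$-module $B$ is finitely generated. For large $j$, and then large $k$, the Artin-Rees lemma shows that
$$B\longrightarrow B/F^kB\ \times\ B[1/p]\ \times\ (B/p^jB)[1/F]$$
is injective. Since $\Gamma/F^k\Gamma$ is finite, the image of \eqref{module equation} in the first factor is a semilinear condition.

As in Step 1, a power of $p$ maps the identity component of the special fibre of $G\times\G_m^r$ into a semiabelian variety over $\Fq$. So $p^{e'}\chi'(F)=0$ on $\overline H$, for some $e'$ and some monic squarefree $\chi'\in\Z[x]$ whose roots are Weil numbers. Hence $B[1/p]$ has finite dimension over $\Q_p$, and $F$ acts on it semisimply. The image of \eqref{module equation} in $B[1/p]$ can therefore be tested with finitely many linear forms $\ell\colon B\to\overline\Q_p$ such that $\ell\circ F=\lambda\ell$ for a Weil number $\lambda$. The sequence $\ell(\eta_n)$ satisfies a linear recurrence over $\Q$, because $\phi'$ is a root of a nonzero integer polynomial. Expanding in a basis of $\overline\Q_p$ over $\overline\Q$, we get finitely many equations of type (A).

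The third factor is a finitely generated module over $(\Z/p^j)((F))$, an Artinian local ring with maximal ideal $(p)$. So it is a direct sum of modules $(\Z/p^i)((F))$. Each of these embeds in $W_i(K')$ by $F\mapsto[\kappa]$, where $K'$ is an algebraic closure of $\F_p((\kappa))$. By the Cayley-Hamilton theorem, $\eta_n$ satisfies a monic recurrence over $\Lambda$. This gives equations of type (B).

If $G$ is semiabelian we may take $e'=0$. Then $B$ is finitely generated over $\Z_p$, and the third factor is zero.
\end{proof}

\section{Diophantine results}
\label{section diophantine}

To prove Theorem~\ref{diophantine} we expand the solution $n$ in a Puiseux series, as in \cite{CZ00,CGSZ}. With many terms, the coefficients of this series vary in infinitely many number fields, and the Subspace Theorem no longer applies. We use instead Pad\'e-type approximations, in the spirit of \cite{Beukers,FR}. These require series with rational coefficients. Following Thue's principle, a second and much smaller solution serves to remove the irrational constants.

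\subsection{Blocks and algebraic series}

Fix a nonprincipal ultrafilter on $\N$. We work in the ultrapowers $\st\Z\subset\st\Q\subset\st\C$, whose elements are sequences indexed by $\nu\in\N$. Limits and the symbols $o$ and $O$ refer to the ultrafilter, and heights are logarithmic.

A \emph{scale} is an $N\in\st\N$ which tends to infinity. The elements of $\st\Q$ of height $o(N)$ form a field $\cK_N$, which is algebraically closed in $\st\Q$. A \emph{block of scale $N$} is a tuple $x=(p^{-a_1},\dots,p^{-a_s})$, with $a_i\in\st\N$, such that the limits of the $a_i/N$ are positive real numbers, linearly independent over $\Q$. Its coordinates are algebraically independent over $\cK_N$, because in a nonzero polynomial one term dominates. A \emph{chain} is a list of blocks $x_1,\dots,x_r$ whose scales satisfy $N_j=o(N_{j+1})$.

Let $A$ be the $\Q$-algebra generated by the $p^m$ with $m\in\st\Z$. Any finitely many $p^{m_1},\dots,p^{m_s}$ lie in $\Q[x_1^{\pm1},\dots,x_r^{\pm1}]$ for some chain. Indeed, suppose $N=\max|m_i|$ is unbounded. After a change of basis in $\mathrm{GL}_s(\Z)$, the nonzero limits of the $m_i/N$ are positive and independent. They give the last block, and we repeat with the remaining exponents. So $A$ is a directed union of Laurent polynomial rings, and it is integrally closed.

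A sequence of series $\beta=\sum\beta_IX^I\in\Q[[X]]$ has \emph{size} $O(N)$, or $o(N)$, if
$$D^{|I|+1}\beta_I\in\Z\quad\text{and}\quad|\beta_I|\le D^{|I|+1}\quad\text{for all }I,$$
where $D\in\st\N$ and $\log D$ is $O(N)$, or $o(N)$. We use Eisenstein's theorem in its standard quantitative form. Consider a polynomial system of bounded degree with invertible Jacobian, whose coefficients and initial values have height $O(h)$, where $h\ge1$. Then its power series solution has size $O(h)$.

A \emph{$G$-series of scale $N$} is a sequence of series of size $o(N)$ which is a root of a nonzero polynomial in $\Z[X,Y]$ of bounded degree and height $o(N)$. It converges at each block $x$ of scale $N$. Every algebraic series in $\cK_N[[X]]$ is a component of the solution of a system as above. Solving this system at each index, we regard it as a $G$-series. An algebraic series over $\overline{\cK_N}\subset\st\C$ is a finite $\overline{\cK_N}$-linear combination of these, so it too has a value $\beta(x)$, and
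\begin{equation}
\label{truncation}
\beta(x)=\sum_{|I|<l}\beta_Ix^I+O\bigl(e^{o(N)}\max|x_i|^l\bigr)\qquad\text{for each }l\in\N.
\end{equation}
Evaluation at $x$ is a ring homomorphism. It is injective, since a nonzero algebraic series divides a nonzero polynomial.

To \emph{refine} a block $x$ is to replace it by a block $x'$ of the same scale, such that each coordinate of $x$ is a rational constant times a Laurent monomial in $x'$.

\begin{lemma}
\label{Puiseux}
Let $x$ be a block of scale $N$, let $k\subset\cK_N$ be a field, and let $y\in\st\C$ be algebraic over $k(x)$. After refining $x$, we have $y=x^I\beta(x)$, where $I\in\Z^s$ and $\beta$ is an algebraic series whose coefficients generate a finite extension $k(y')$ of $k$. If $\cH$ is the field generated over $k(x)$ by the values at $x$ of the algebraic series in $k[[X]]$, then $\cH(y)=\cH(y')$.
\end{lemma}

\begin{proof}
Take the minimal polynomial of $y$ in $k[X,Y]$, and let $g(X)$ be the product of its leading coefficient and its discriminant. The limit of $(a_i/N)$ lies on no rational hyperplane. So it is interior to a maximal cone of a regular fan refining the normal fan of the Newton polytope of $g$. In the coordinates of this cone, $x$ is still a block and $g$ is a monomial times a unit. By the Abhyankar-Jung theorem \cite{PR}, all the roots are then monomials times elements of $\overline k[[X^{1/e}]]$, for some $e$. Since the $a_i$ are constant modulo $e$, a further refinement removes $e$. Evaluating the factorization at $x$ gives the first assertion.

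Let $E$ be the fraction field of the ring of algebraic series in $k[[X]]$. An automorphism of $\overline k/k$ fixes $\beta$ if and only if it fixes $y'$. So $E(\beta)=E(y')$, and we evaluate at $x$.
\end{proof}

\subsection{An approximation theorem}

We need Faltings' Product Theorem, in the explicit form of Evertse \cite{Evertse}. Passing from a subvariety to a hypersurface by means of its Chow form, we state it as follows.

\begin{theorem}
\label{product}
Fix groups of variables $X_1,\dots,X_r$, with $r\ge2$, and fix $\varepsilon>0$. There is a constant $c$ with the following property. Let $d_j\ge cd_{j+1}$ be positive integers, and let $Q\in\Z[X_1,\dots,X_r]$ be nonzero, of degree at most $d_j$ in $X_j$. Suppose that $\partial^JQ$ vanishes at a rational point $(x_1,\dots,x_r)$ whenever $\sum|J_j|/d_j\le\varepsilon$. Then some $x_j$ is a zero of a nonzero polynomial in $\Z[X_j]$ of degree at most $c$ and height at most $c(d_1+h(Q))/d_j$.
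\end{theorem}

\begin{proposition}
\label{gap}
Let $x_1,\dots,x_r$ be a chain, and let $N$ be a scale with $N_r=o(N)$. Let $\cG$ be the $\cK_N$-algebra generated by the values at $x_j$ of the $G$-series of scale $N_j$, for $j\le r$. Let $\alpha_1,\dots,\alpha_l\in\cG$ and let $k_1,\dots,k_l\in\st\Z$ be $O(N)$. If $y\in\st\Z$ satisfies
$$\Bigl|y-\sum_i\alpha_ip^{k_i}\Bigr|\le p^{-3N},$$
then $y$ is a $\cK_N$-linear combination of the $p^{k_i}$.
\end{proposition}

\begin{proof}
Adding blocks of smaller scale, we may assume $r\ge2$. Write $x=(x_1,\dots,x_r)$. Let $X$ and $T$ be corresponding tuples of variables, related by $X=x(1+T)$ in each coordinate. The weight of a multi-index $I$ is defined by $x^I=p^{-\wt I}$. Each variable has weight $o(N)$, and this weight tends to infinity. For a sequence of series in $T$, let $\ord$ denote the least weight of a monomial which occurs.

\emph{Step 1: a zero estimate.}
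Let $\cR$ be the ring of sequences of polynomials in $\Q[X]$ of weight $O(N)$ whose coefficients have absolute values, and a common denominator, at most $e^{o(N)}$. Each nonzero $Q\in\cR$ has $\ord Q=o(N)$. Otherwise we apply Theorem~\ref{product} with $d_j\asymp N/N_j$. As $d_1+h(Q)=o(N)$, some $x_j$ would be a zero of a nonzero polynomial of bounded degree and height $o(N_j)$, which is impossible.

Let $\cD$ be the algebraic closure of $\Frac\cR$ in the fraction field of the ultrapower of $\Q[[T]]$. It is stable under the partial derivatives. Taken modulo the convex subgroup of values $o(N)$, $\ord$ is a valuation which is trivial on $\Frac\cR$, and hence on $\cD$. Thus
\begin{equation}
\label{zero estimate}
\ord f=o(N)\quad\text{for all nonzero }f\in\cD.
\end{equation}
Moreover $\cD\cap\st\Q=\cK_N$. Indeed, in an algebraic equation over $\cR$ for an element of $\st\Q$, the coefficients of a suitable monomial in $X$ give a nontrivial equation over $\cK_N$.

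\emph{Step 2: writing the $\alpha_i$ as constant functions.}
Write $\alpha_i=a_i(\beta_1(x),\dots,\beta_h(x))$, where $a_i$ is a polynomial over $\cK_N$ and each $\beta_\mu$ is a $G$-series of scale $N_j$ in one group $X_j$. Multiplying $\beta_\mu$ by a polynomial, we may assume that its minimal polynomial $P_\mu\in\Z[X_j,Y_\mu]$ is monic in $Y_\mu$. It has bounded degree and, by Gelfond's inequality, height $o(N_j)$. So $P_\mu(x,Y_\mu)$ has simple roots. By Hensel's lemma there is a unique
$$Z_\mu\in\Q[[T_j]][Y_\mu]/(P_\mu(X,Y_\mu))\quad\text{with}\quad P_\mu(x,Z_\mu)=0,\quad Z_\mu\equiv Y_\mu\pmod{T_j}.$$
Its coordinates in the basis of powers of $Y_\mu$ solve a system with invertible Jacobian, of bounded degree and height $O(N_j)$. So they lie in $\cD$, and they are series in $T_j$ of size $O(N_j)$.

Reduce $a_i(Z_1,\dots,Z_h)$ modulo the $P_\mu(X,Y_\mu)$, and write the result as $\sum_\kappa b_{i\kappa}(T)Y^\kappa$. Under $Y_\mu\mapsto\beta_\mu(X)$, the element $Z_\mu$ becomes a root of $P_\mu(x,\cdot)$ in $\R[[T]]$, so it becomes the constant $\beta_\mu(x)$. Hence
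\begin{equation}
\label{horizontal}
\sum_\kappa b_{i\kappa}(T)\,\beta^\kappa(X)=\alpha_i\quad\text{in }\R[[T]].
\end{equation}
The $b_{i\kappa}$ lie in $\cD$. A monomial of weight at most $\delta N$ has degree $O(\delta N/N_j)$ in $T_j$. So there is a constant $c$ such that, for each $\delta>0$, the coefficients of weight at most $\delta N$ of the $b_{i\kappa}$ have absolute values, and a common denominator, at most $p^{c\delta N+o(N)}$.

\emph{Step 3: the auxiliary polynomial.}
We seek a nonzero $Q\in\Z[X]$ of weight at most $N$ such that, for all $i$ and $\kappa$, the series $Q\beta^\kappa\in\Q[[X]]$ has no monomial of weight in $(N+k_i,\,N+k_i+\varepsilon N]$. The ratio of the number of equations to the number of unknowns is $O(\varepsilon)+o(1)$. We fix $\varepsilon\in(0,1)$ so that it is at most $1/2$. The coefficients of weight $O(N)$ of $\beta^\kappa$ have joint height $\sum_jO(N/N_j)\,o(N_j)=o(N)$. So Siegel's lemma gives a solution $Q\in\cR$.

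Write $Q\beta^\kappa=A_{i\kappa}+R_{i\kappa}$, where $A_{i\kappa}\in\cR$ collects the monomials of weight at most $N+k_i$. Put
$$\Theta_i=\sum_\kappa b_{i\kappa}A_{i\kappa}\in\cD,\qquad\Theta=yQ-\sum_ip^{k_i}\Theta_i.$$
Consider the coefficients of $p^N\Theta$, as a series in $T$, of weight at most $\delta N$. We have $p^Nx^I\in\Z$ for $\wt I\le N$, and $p^{N+k_i}x^I\in\Z$ for $\wt I\le N+k_i$. So these coefficients have denominators at most $p^{c\delta N+o(N)}$. On the other hand, \eqref{horizontal} gives
$$\Theta=\Bigl(y-\sum_i\alpha_ip^{k_i}\Bigr)Q+\sum_{i,\kappa}p^{k_i}b_{i\kappa}R_{i\kappa}.$$
The coefficient of $X^I$ in $Q\beta^\kappa$ is at most $p^{o(N)+o(1)\wt I}$, uniformly in $I$. The coefficients of $X^I$ as a polynomial in $T$ are at most $2^{|I|}p^{-\wt I}$. So the coefficients of $R_{i\kappa}$ as a series in $T$ are at most $p^{-N-k_i-\varepsilon N+o(N)}$, and those of $Q$ are at most $p^{o(N)}$. The coefficients of $p^N\Theta$ under consideration are therefore at most $p^{(c\delta-\varepsilon)N+o(N)}$. If $2c\delta<\varepsilon$ they must vanish. Hence $\ord\Theta\ge\delta N$ for a fixed $\delta>0$.

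\emph{Step 4: a Wronskian.}
Among $Q,\Theta_1,\dots,\Theta_l$ choose a basis $f_0=Q,f_1,\dots,f_k$ of their span over $\st\Q$. Some generalized Wronskian $W(f_0,\dots,f_k)$, involving derivatives of order at most $k$, is nonzero. Write $\Theta_i=\sum_j\lambda_{ij}f_j$. By Cramer's rule, $\lambda_{ij}\in\cD\cap\st\Q=\cK_N$. We have
$$W(\Theta,f_1,\dots,f_k)=\Bigl(y-\sum_i\lambda_{i0}p^{k_i}\Bigr)W(f_0,\dots,f_k).$$
The left side has order at least $\delta N-o(N)$. By \eqref{zero estimate}, it follows that $y=\sum\lambda_{i0}p^{k_i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diophantine}]
We first show that if $y\in\st\Q$ is algebraic over $\Q(x_1,\dots,x_r)$ for some chain, then $y\in\Frac A$. We use induction on $r$, the case $r=0$ being clear. After multiplying $y$ by a nonzero element of $\Z[x_1^{-1},\dots,x_r^{-1}]$, it is integral over this ring. So we may assume $y\in\st\Z$.

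Put $y_r=y$. For $j=r,\dots,1$ in turn, apply Lemma~\ref{Puiseux} to $y_j$, the block $x_j$ and the field $k_{j-1}=\Q(x_1,\dots,x_{j-1})$. This refines $x_j$ and gives $y_{j-1}$ and $\cH_j$ with $\cH_j(y_j)=\cH_j(y_{j-1})$. The last element $\gamma=y_0$ is a constant algebraic number. We have $y=x_r^I\beta(x_r)$, where the coefficients of $\beta$ lie in
$$k_{r-1}(y_{r-1})\subset\cH_1\cdots\cH_{r-1}(\gamma).$$
Moreover $\gamma\in\cH_1\cdots\cH_r(y)$. Now $y$ is rational, and the generators of $\cH_j$ are algebraic over $\Q(x_1,\dots,x_j)$. So the constant $\gamma$ is a polynomial, with coefficients in $\st\Q$, in finitely many values of $G$-series at $x_1,\dots,x_r$.

We read this identity at a much earlier index. The identity itself, and the assertions that the $x_j$ form a chain and that the series are $G$-series, amount to countably many conditions, each valid for almost all $\nu$. So there are indices $\nu_1<\nu_2<\cdots$ along which the identity holds and all the limits involved are ordinary limits. Let $i(\nu)$ tend to infinity so slowly that, at the index $\nu_{i(\nu)}$, the scale $N_r$ and the heights of the coefficients of the polynomial are at most $\sqrt{N_1(\nu)}$. Reindexing by $\nu\mapsto\nu_{i(\nu)}$ gives blocks $x_j'$ such that
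$$x_1',\dots,x_r',x_1,\dots,x_{r-1}$$
is a chain. Let $\cG$ be the algebra of Proposition~\ref{gap} for this chain and $N=N_r$. The reindexing does not change $\gamma$, so $\gamma\in\cG$. Hence all the coefficients of $\beta$ lie in $\cG$.

By \eqref{truncation} and Proposition~\ref{gap}, $y=g(x_r)$ for a Laurent polynomial $g$ over $\cK_N$. Since evaluation is injective, $g=X^I\beta$. So the coefficients of $g$ lie in $\st\Q$ and are algebraic over $k_{r-1}$. By induction they lie in $\Frac A$, and so does $y$.

Suppose now that the theorem fails. Enumerate the countably many sets $\{\sum d_jp^{k_j}\colon k_j\in\N_0\}$, and choose a solution $n_\nu$ outside the first $\nu$ of them. Then $y=(n_\nu)\in\st\Z$ is integral over $A$. By the above $y\in\Frac A$, and so $y\in A$. Write $y=\sum d_jp^{k_j}$ with $d_j\in\Q^*$ and $k_j\in\st\Z$. We may assume that the differences of the $k_j$ are unbounded, and that a bounded $k_j$ is zero. No $k_j$ tends to $-\infty$, because $y$ is $p$-integral. Thus almost all $n_\nu$ lie in one of our sets, a contradiction.
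\end{proof}

\subsection{The equations of types (A) and (B)}

Call a set of pairs $(n,m)$ \emph{sparse} if it has the form
$$\Bigl\{(n,m)\colon n=\sum_jd_jp^{k_j}\text{ and }(n,m,k)\in E\text{ for some }k\in\N_0^r\Bigr\},$$
with $d_j\in\Q$ and $E$ semilinear. By Lemma~\ref{power sums}, the intersection of a sparse set with a sparse or semilinear set is sparse.

We use two theorems of Laurent. The first says that a subvariety of a complex torus meets a finitely generated subgroup in a finite union of cosets \cite{Laurent}. The second concerns an equation $\sum_lP_l(x)a_l^x=0$ in $x\in\Z^s$, where the $P_l$ are polynomials over $\overline\Q$ and $a_l\in(\overline\Q{}^*)^s$. If $x=0$ is the only vector for which all the $a_l^x$ are equal, then only finitely many solutions have no vanishing proper subsum \cite[Theorem~7.1]{Schmidt}.

\begin{proposition}
\label{type A}
The solutions of an equation of type \textup{(A)} form a finite union of semilinear sets and sparse sets.
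\end{proposition}

\begin{proof}
For fixed $n$ the solutions form a semilinear set, by Lemma~\ref{power sums}. So we may discard finitely many $n$ and pass to residue classes. Then $u_n=\sum P_l(n)\mu_l^n$, where no ratio of two of the $\mu_l$ is a root of unity, and each $\mu_l$ is either an integer power of $\lambda$ or multiplicatively independent of $\lambda$.

Each solution splits the equation into minimal vanishing subsums. It therefore suffices to treat one subsum, and to cover the pairs for which it vanishes minimally by finitely many semilinear or sparse sets on which it vanishes. If it contains no term $P_l(n)\mu_l^n$, we apply Lemma~\ref{power sums}. If it contains two such terms, or one with $\mu_l$ independent of $\lambda$, then $n$ is bounded by Laurent's second theorem (or trivially, if there is only one term). There remains an equation
$$P(n)=\sum_ic_i\lambda^{m_i'},\qquad m_i'=m_i-bn,$$
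with $b\in\Z$. By Lemma~\ref{power sums} we may assume that $P$ is nonconstant.

Suppose that some power of $\lambda$ is rational, so that some power of $\lambda$ is a power of $p$. After fixing the residues of the $m_i'$, we may assume $\lambda=p$. Apply a $\Q$-linear form $\overline\Q\to\Q$ which does not kill the leading coefficient of $P$. Theorem~\ref{diophantine} then gives $n=\sum d_jp^{k_j}$, with finitely many choices for $(d_j)$. After this substitution the equation is a semilinear condition on $(k,m')$, by Lemma~\ref{power sums}. So we obtain sparse sets.

Suppose that no power of $\lambda$ is rational. Then $\lambda^\sigma/\lambda$ is not a root of unity for some automorphism $\sigma$ of $\overline\Q$. Since $|\lambda^\sigma|=|\lambda|>1$, these two numbers are multiplicatively independent. Put $f(m')=\sum c_i\lambda^{m_i'}$, and let $R$ be an irreducible polynomial with $R(P,P^\sigma)=0$. Each solution satisfies $R(f(m'),f(m')^\sigma)=0$. By Laurent's first theorem, the $m'$ with this property form finitely many cosets of subgroups. On each coset, by independence, the Zariski closure of the points $(\lambda^{m'},(\lambda^\sigma)^{m'})$ is the product of the closures of their two projections. So $R(f(m'),f(m'')^\sigma)=0$ for all $m'$ and $m''$ in the coset. Fixing $m''$, we see that $f(m')$ takes finitely many values. Hence $n$ is bounded.
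\end{proof}

For type (B) we use the theorem of Moosa and Scanlon \cite[Theorem~B]{MS} for tori, in additive notation. In characteristic $p$, a subvariety of a torus meets a finitely generated subgroup $\Gamma$ in a finite union of sets $\{a_0+\sum_jp^{lk_j}a_j\colon k_j\in\N_0\}+\Gamma'$. Here $l\in\N$, the $a_j$ are points of the torus, and $\Gamma'$ is a subgroup of $\Gamma$.

\begin{proposition}
\label{type B}
The solutions of an equation of type \textup{(B)} form a finite union of sets
\begin{equation}
\label{B set}
\{(n,m)\colon(n,m,p^k)\in E\text{ for some }k\in\N_0^r\},\qquad E\text{ semilinear}.
\end{equation}
\end{proposition}

\begin{proof}
The quotient of $W_j(K')[x]$ by the polynomial of the recurrence is a product of Artinian local rings with residue field $K'$. In each factor, $x$ is either nilpotent or equal to $[\mu](1+\epsilon)$ with $\epsilon$ nilpotent, and $1+\epsilon$ has finite order. So, for large $n$ in a fixed residue class, $u_n=\sum d_l[\mu_l^n]$ with $\mu_l\in K'^*$. For a single value of $n$ the same holds trivially.

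The Witt coordinates of the equation are polynomials in the $\mu_l^n$ and the $\kappa^{m_i}$. So the equation says that the point $(\mu_l^n,\kappa^{m_i})_{l,i}$ lies on a subvariety of a torus, and we apply the theorem just quoted. In the group generated by $\Gamma$ and the $a_j$, membership in each resulting set is a system of linear equations and congruences in $n$, $m$ and the $p^{lk_j}$. Finally, $l\mid k$ if and only if $p^k\equiv1\pmod{p^l-1}$.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{semiabelian}}
\label{section proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
By Remark~\ref{moves} and Proposition~\ref{embedding} we may assume that $G$ is commutative. We apply Theorem~\ref{reduction} and Propositions~\ref{type A} and~\ref{type B}. Thus $S$ is a finite union of sets $NS'+r$, where $S'$ is the projection to $n$ of a finite intersection of semilinear sets, sparse sets and sets of the form \eqref{B set}.

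Suppose that a sparse set occurs in the intersection. After eliminating $m$, the set $S'$ consists of the $n=\sum d_jp^{k_j}$ such that $(n,k,p^{k'})$ lies in a semilinear set for some $k'$. Substituting for $n$, we see that $S'$ is an exponential $p$-set.

Otherwise $S'=\{n\colon(n,p^k)\in E\text{ for some }k\}$, with $E$ semilinear. After splitting $E$, we may assume that it is defined by conditions on $p^k$ alone, a congruence $n\equiv n_0\pmod d$, and inequalities $n\ge\ell_i(p^k)$ and $n\le\ell_i'(p^k)$. Here the $\ell_i$ and $\ell_i'$ are affine forms over $\Q$, and $n\ge0$ is one of the inequalities. So each $k$ contributes a string of consecutive terms of one arithmetic progression.

If these strings have bounded length, then each $n\in S'$ equals $\ell_i(p^k)+c$, for one of finitely many pairs $(i,c)$. So $S'$ is a finite union of exponential $p$-sets.

If they do not, then $S$ contains arbitrarily long strings of difference $Nd$ in the class of $Nn_0+r$. The descending chain of closed sets $\bigcap_{j\le J}\Phi^{-Ndj}(V)$ stabilizes. Hence a sufficiently long string in $S$ extends to an infinite arithmetic progression in $S$. This progression contains all but finitely many elements of $NS'+r$, which completes the proof.
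\end{proof}

\begin{proof}[Proof of Theorem~\ref{semiabelian}]
Now equations of type (B) do not occur. So each $S'$ is either semilinear, and hence a finite union of arithmetic progressions, or of the form
$$S'=\{n=\sigma(k)\colon k\in\N_0^r,\ (n,k)\in E\},\qquad\sigma(k)=\sum_jd_jp^{k_j},$$
with $E$ semilinear. The vanishing of a subsum of $\sigma$ is a semilinear condition. We split $E$ accordingly and eliminate the variables of a maximal vanishing subsum. So we may assume that no subsum vanishes, and then $k_j=O(\log n)$ for $n\ge2$, by Lemma~\ref{power sums}.

Each inequality defining $E$ in which $n$ appears therefore has a constant truth value on the pairs $(\sigma(k),k)$ with $\sigma(k)\ge n_0$, for some $n_0$. The condition $\sigma(k)\ge n_0$ is semilinear in $k$, by Lemma~\ref{power sums}. The integrality of $\sigma(k)$ and the congruences involving it are also semilinear in $k$, since the powers of $p$ are eventually periodic modulo each integer. Hence $S'$ is the union of a finite set and of $\sigma(E')$, for a semilinear set $E'\subset\N_0^r$. Finally, $E'$ is a finite union of sets $v_0+\N_0v_1+\dots+\N_0v_l$, and $\sigma(v_0+n_1v_1+\dots+n_lv_l)$ is a polynomial over $\Q$ in $p^{n_1},\dots,p^{n_l}$.
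\end{proof}

\end{document}
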